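\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\P{\mathbb P}\def\K{\mathbb K}\def\E{\mathsf E}
\def\O{\mathcal O}\def\F{\mathcal F}\def\eps{\varepsilon}
\def\m{\mathfrak m}\def\n{\mathfrak n}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}
\def\ord{\operatorname{ord}}

\title{On the number of solutions of the $S$--unit equation\\ and the sum--product phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for any set $S$ of $s$ primes the equation $\alpha_1x+\alpha_2y=1$ has at most $\exp(o(s))$ solutions in rational $S$--units, uniformly in $S,\alpha_1,\alpha_2$. This improves the exponential bound of Evertse. As a consequence, every set $A$ of integers composed of $O(\log|A|)$ primes has additive energy $|A|^{2+o(1)}$, and its non--zero shifts have multiplicative energy $|A|^{2+o(1)}$. In particular, the Erd\H{o}s--Szemer\'edi conjecture holds for such sets.
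\end{abstract}

\section{Introduction}

For finite sets $A,B\subset\Q$ write
\[
A+B=\{a+b: a\in A,\ b\in B\},\qquad AB=\{ab: a\in A,\ b\in B\}.
\]
Erd\H{o}s and Szemer\'edi \cite{ES} conjectured that $\max\{|A+A|,|AA|\}\ge|A|^{2-o(1)}$ for $A\subset\Z$. The analogous statement for real numbers is false \cite{BSSZ}, so a proof must use the arithmetic of the integers. Shkredov \cite{Sh} used this arithmetic, in the form of GCD sums, to show that intervals and suitable shifts of sets with small sumset expand under multiplication. We study the opposite direction: how many additive relations can hold among numbers built from a given set of primes?

Let $S$ be a finite set of primes. An {\it $S$--unit} is a rational number of the form $\pm\prod_{p\in S}p^{n_p}$, $n_p\in\Z$. Our main result is the following.

\begin{theorem}\label{t:main}
For every $\eps>0$ there is $C(\eps)$ with the following property. For any set $S$ of $s$ primes and any $\alpha_1,\alpha_2\in\Q^*$ the equation
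\begin{equation}\label{f:unit}
\alpha_1x+\alpha_2y=1
\end{equation}
has at most $C(\eps)e^{\eps s}$ solutions in $S$--units $x,y$.
\end{theorem}

This should be compared with the classical bound of 1984.

\begin{theorem}[Evertse \cite{Ev84}]\label{t:Ev}
Equation \eqref{f:unit} has at most $3\cdot7^{2s+3}$ solutions in $S$--units.
\end{theorem}

Beukers and Schlickewei \cite{BS} obtained a bound exponential in the rank for arbitrary subgroups of $\C^*$. As far as we know, all earlier unconditional bounds depending only on $s$ are exponential. Erd\H{o}s, Stewart and Tijdeman \cite{EST} conjectured that the maximal number of solutions of $x+y=1$ is $\exp(s^{2/3+o(1)})$, and there are examples with $\exp(s^{2-\sqrt2-o(1)})$ solutions \cite{KS}.

Theorem \ref{t:main} has the following consequence (the energies are defined in Section \ref{sec:def}).

\begin{corollary}\label{c:sp}
Let $A$ be a finite set of $S$--units, where $|S|\le C\log|A|$, and let $z\in\Q^*$. Then for any $\eps>0$
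\[
\E^+(A),\ \E^\times(A+z)\ll_{C,\eps}|A|^{2+\eps}.
\]
In particular, $|A\pm A|,\ |(A+z)(A+z)|\gg_{C,\eps}|A|^{2-\eps}$.
\end{corollary}

Theorem \ref{t:Ev} gives this only when $|S|=o(\log|A|)$, which never happens for squarefree numbers. The range $|S|\asymp\log|A|$ is the critical one, since the counterexample in \cite{BSSZ} is built on a group of units whose rank is comparable with $\log|A|$. The papers \cite{HRSZ}, \cite{ABP}, \cite{ZZW} obtain the sum--product exponents $5/3$, $12/7$ and $2$ under a different hypothesis, namely, that each element has $o(\log|A|/\log\log|A|)$ prime factors.

Sets of divisors, which give the standard examples of large GCD sums, also fall within Corollary \ref{c:sp}.

\begin{corollary}\label{c:div}
For any $z\ne0$ a positive integer $n$ has $O_\eps(\tau(n)^\eps)$ pairs of divisors with sum or difference $z$. Hence it has $O_\eps(\tau(n)^{1+\eps})$ triples of divisors with $d_1+d_2=d_3$.
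\end{corollary}

Letendre \cite{L} bounded the number of such triples by $\tau(n)^{2-\delta}$. The exponent $1$ is optimal because $d+d=2d$.

Our argument uses compactness and gives no explicit rate in the term $o(s)$. The conjecture of \cite{EST} remains open, as does the Erd\H{o}s--Szemer\'edi conjecture for general sets of integers.

Let us describe the method. Exponentially many solutions must satisfy many multiplicative relations of bounded length. Together with \eqref{f:unit}, these relations force the solutions to be, at many primes, values of convergent power series with integer coefficients in a bounded number of parameters. We then build a family of numbers of small height and count it twice. Liouville's inequality gives an upper bound, while the growth of our series at complex points gives a larger lower bound. The idea was suggested by the Hodge index theorem for arithmetic surfaces, as it is used by Bost and Charles \cite{BC}, and by the theorem of Jiang, Tidor, Yao, Zhang and Zhao \cite{J} on the multiplicity of the second eigenvalue of a graph. Neither result is used in the proof.

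\section{Definitions and preliminaries}\label{sec:def}

The energy $\E^+(A)$ counts the solutions of $a_1+a_2=a_3+a_4$ in $A$, and $\E^\times(A)$ counts those of $a_1a_2=a_3a_4$. By $h$ we denote the absolute logarithmic Weil height. The letters $c,C$ stand for positive constants which may change from line to line.

A {\it solution} is a pair $x=(u,v)$ with $u+v=1$ such that $u/\alpha_1$ and $v/\alpha_2$ are $S$--units. Write $u=-a_1/a_3$, $v=-a_2/a_3$, where $a_1+a_2+a_3=0$ and the integers $a_i$ are coprime, and put $h(x)=\log\max|a_i|$. The part of $|a_i|$ prime to $S$ is the same for all solutions. We multiply pairs coordinatewise and write $X^{(k)}$ for the $k$--fold product set. Permuting the $a_i$ gives an equation of the same type and preserves the relations $x_1\cdots x_k=x_1'\cdots x_k'$.

We need Evertse's form of Roth's lemma \cite[Theorem 3]{Ev95}.

\begin{theorem}\label{t:Roth}
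Let $m\ge2$, and let $G\ne0$ be an integer form of multidegree $(d_1,\dots,d_m)$ in $m$ pairs of variables, where $d_i/d_{i+1}\ge2m^3$. Let $P_i\in\P^1(\Q)$ satisfy
$d_ih(P_i)>(3m^3)^m(d_1+\dots+d_m+\log\|G\|_2)$.
Then some partial derivative of $G$, of order $e_i$ in the $i$th pair and with $\sum e_i/d_i<1$, does not vanish at $(P_1,\dots,P_m)$.
\end{theorem}

The next lemma is a variant of the Sauer--Shelah lemma. The proof follows Pajor and Mendelson--Vershynin, see \cite{MV}. Suppose that every element of a finite set $U$ has, at each $p\in J$, a symbol from an alphabet of size $q\ge2$, and that at each $p$ some pairs of distinct symbols are called {\it far}. A set $I\subseteq J$ is {\it shattered} if one can choose a far pair at each $p\in I$ so that all $2^{|I|}$ resulting patterns occur in $U$.

\begin{lemma}\label{l:sh}
Let $1\le|J|\le s$ and $|U|\ge e^{cs}$. If any two distinct elements of $U$ have far symbols for at least half of the $p\in J$, then there is a shattered set of size $\gg_c s/\log^2q$.
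\end{lemma}
\begin{proof}
Let $N(U')$ count the sets shattered by $U'\subseteq U$, together with their choices of pairs. If $|U'|\ge2$, then at some $p$ there are two far symbols, each carried by at least $|U'|/4q^2$ elements. Let $U_0,U_1$ be the two corresponding subsets. A configuration shattered by both can be extended by $p$, so $N(U')\ge N(U_0)+N(U_1)$. By induction $\log N(U)\gg s/\log q$. But there are at most $(esq^2/i)^i$ configurations of size at most $i$.
\end{proof}

Let $T$ be a finite tuple of variables. In a power series ring, $\m$ denotes the ideal generated by all the variables. A series $\sum f_{\mathbf a}T^{\mathbf a}$ is {\it Eisenstein} if $N^{|\mathbf a|+1}f_{\mathbf a}\in\Z$ for some positive integer $N$ and all $\mathbf a$. Let $\O$ be the local ring of Eisenstein series which converge near the origin of the complex space.

Order the monomials by degree and then lexicographically, and call the least monomial of a series {\it initial}. Modulo an ideal $\fc\subset\Q[[T]]$, every series has a unique {\it normal form} which involves no initial monomial of an element of $\fc$. Normal forms commute with extension of scalars. The following lemma is a version of the Grauert--Hironaka division theorem.

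\begin{lemma}\label{l:div}
$(a)$ If $\fc$ is generated by Eisenstein series, then normal forms of Eisenstein series are Eisenstein.

$(b)$ If $\fc\R[[T]]$ is generated by convergent series, then normal forms of convergent real series are convergent.

$(c)$ The ring $\O$ is Noetherian. If $\fc$ is generated by elements of $\O$ and $d=\dim\Q[[T]]/\fc$, then for $\ell\ge n$ the integer polynomials of degree less than $n$ with coefficients bounded by $e^\ell$ lie in at most $\exp(O_{\fc}(n^d\ell))$ classes modulo $\fc+\m^n$.
\end{lemma}
\begin{proof}
By Dickson's lemma, finitely many polynomial combinations $f_i$ of the given generators have initial monomials generating all initial monomials of the ideal. Normalize their initial coefficients to be $1$. Choose positive integer weights $w_j$ for which each initial monomial is strictly the lightest in its $f_i$.

In case $(a)$, substitute $T_j\to N^{w_j}T_j$ and normalize again. For a suitable $N$ all $f_i$ become integral, so division by them preserves integrality. In case $(b)$, substitute $T_j\to N^{-w_j}T_j$ and normalize again. For large $N$ the non--initial coefficients of each $f_i$ have $\ell^1$--norm at most $1/2$, so the division converges in $\ell^1$. In both cases the conclusion applies to the quotients as well as to the remainder. In particular, every ideal of $\O$ is generated by its $f_i$.

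For the last claim, the same substitutions show that the coefficients of degree less than $n$ in our normal forms have a common denominator $e^{O(n)}$ and have size $e^{O(\ell)}$. Only $O(n^d)$ monomials can occur.
\end{proof}

Finally, we use ultraproducts and Loeb measure, see \cite{Cut}. We need countable saturation, overspill, approximation of measurable sets from inside by internal sets, and Keisler's Fubini theorem. All constants, including implied ones, are standard real numbers.

\section{The proof of the main result}\label{sec:main}

We first reduce to solutions of comparable height. This is Roth's method, with weights which are allowed to depend on the solution.

\begin{lemma}\label{l:windows}
For $s\ge1$ the heights of all solutions lie in $O(s^3)$ intervals of the form $[H,2H]$.
\end{lemma}
\begin{proof}
Put $m=\lceil1000s\log4s\rceil$ and $E=(3m^3)^{2m}$. Let $h_0\ge\log2$ be the least height of a solution. It is enough to show that there are no solutions $x_1,\dots,x_m$ whose heights satisfy $h_i\ge Eh_{i-1}$ for $1\le i\le m$.

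Suppose they exist. For $w\in S\cup\{\infty\}$ let $L_{w,i}$ be the one among the linear forms $a_1,a_2,a_3$ which is $w$--adically smallest at $x_i$. Define $\lambda_{w,i}\in[0,1]$ by
\[
|L_{w,i}(x_i)|_w=e^{-\lambda_{w,i}h_i}\max_j|a_j(x_i)|_w,
\]
and put $\Lambda_w=\sum_i\lambda_{w,i}$. The part of $|a_1a_2a_3|$ prime to $S$ is at most $e^{3h_0}$, so $2.9m\le\sum_w\Lambda_w\le3m$.

Let $d_i=\lfloor D/h_i\rfloor$ with $D$ large. For each $w$, expand a form $G$ of multidegree $(d_i)$ in the monomials $\prod L_{w,i}^{j_i}(L'_{w,i})^{d_i-j_i}$, where $L'_{w,i}$ is another of the three linear forms. We require the coefficient to vanish whenever
\[
\sum_i\lambda_{w,i}j_i/d_i<\Lambda_w/2-\sqrt{\Lambda_w\log4s}.
\]
By Hoeffding's inequality this concerns a proportion at most $(4s)^{-2}$ of the coefficients. Siegel's lemma gives an integer form $G\ne0$ satisfying the conditions for all $w$, with $\log\|G\|_2\ll\sum d_i\ll D/h_1$.

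By Theorem \ref{t:Roth}, a divided derivative of $G$ with $\sum e_i/d_i<1$ takes a non--zero integer value at $(x_1,\dots,x_m)$. The product of its absolute values over $S\cup\{\infty\}$ is at least $1$. Taking logarithms and dividing by $D$, we get
\[
0\le m+1-\sum_w\Big(\frac{\Lambda_w}2-\sqrt{\Lambda_w\log4s}-1\Big)\le-0.45m+\sqrt{3m(s+1)\log4s}+s+2<0,
\]
a contradiction.
\end{proof}

Suppose that Theorem \ref{t:main} fails. By Theorem \ref{t:Ev} and Lemma \ref{l:windows}, there are $\eps>0$ and a sequence of equations with $s\to\infty$, each having at least $e^{\eps s}$ solutions with heights in some interval $[H,2H]$. Put $\Delta=H/s$. From now on constants may depend on this sequence.

\begin{lemma}\label{l:box}
We have $\Delta\to\infty$. Further, for large $s$ there is a set $X$ of at least $e^{\eps s/2}$ of these solutions such that

$(i)$ for distinct $x,x'\in X$ each of the $3s$ numbers $|\ord_p(a_i/a_i')|\log p$ is $O(\Delta)$, and their sum is at least $H/2$;

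$(ii)$ $|X^{(k)}|\le(Ck)^{2s}$ for all $k$.
\end{lemma}
\begin{proof}
For fixed $\sigma>0$ the number of positive integers up to $e^{2H}$ composed of primes from $S$ is at most $e^{2\sigma H}\prod_{p\in S}(1-p^{-\sigma})^{-1}=e^{2\sigma H+o(s)}$. Hence $\Delta\to\infty$.

For each $i$ the integers $\lfloor4\ord_p(a_i)\log p/\Delta\rfloor$, $p\in S$, have sum at most $8s$. Record the positions and the values of the $\lceil\eta s\rceil$ largest ones, and record which $|a_i|$ is smallest. For small fixed $\eta$ there are at most $e^{\eps s/2}$ possible records. Let $X$ correspond to the most popular one. The unrecorded integers are at most $8/\eta$, which gives the upper bound in $(i)$.

The lower bound is the usual gap principle. With $\lambda_i=a_i'/a_i$ we have
\[
(a_1:a_2:a_3)=(\lambda_2-\lambda_3:\lambda_3-\lambda_1:\lambda_1-\lambda_2),
\]
so $H\le\sum h(\lambda_i)+\log2$.

To prove $(ii)$, assume that $|a_3|$ is smallest, so that $|a_1|,|a_2|\ge e^H/2$. For $i=1,2$ let $Q_i$ be the greatest common divisor of all $a_i(x)$, $x\in X$. By construction $\log Q_i\ge\eta H/2$. Quotients of elements of $X$ lie in the group of pairs $(u,v)$ of $S$--units with $u\equiv1\pmod{Q_2}$ and $v\equiv1\pmod{Q_1}$. Every non--trivial element of this group has $\max\{h(u),h(v)\}\ge\eta H/3$. The last expression defines a norm on $\R^{2s}$, and $X^{(k)}$ has diameter at most $4kH$. Comparison of volumes gives $(ii)$.
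\end{proof}

Now pass to an ultraproduct of our sequence, so that $s$ and $\Delta$ are infinite. The set $S$ carries the Loeb measure of the normalized counting measure. Let $F$ be an internal number field of degree at most two, and extend each $\ord_p$ to $F$. For a constant $\delta>0$, chosen in Section \ref{sec:local}, put
\[
\nu_p=\frac{2\log p}{\delta\Delta}\,\ord_p .
\]
The product formula gives Liouville's inequality
\begin{equation}\label{f:Liou}
\sum_{p\in S}\max\{\nu_p(W),0\}\ll h(W)/\Delta,\qquad W\in F^*.
\end{equation}
Take the ring of elements of $F$ whose $\nu_p$ is bounded below by a standard number, and let $\K_p$ be its quotient by the ideal of elements with infinite positive $\nu_p$. By saturation, $\K_p$ is a complete field for the standard part of $\nu_p$. Since $\Delta$ is infinite, all standard non--zero rationals have valuation zero. Thus any series over $\Q$ can be evaluated at elements of $\K_p$ of positive valuation.

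The following proposition is proved in Section \ref{sec:local}.

\begin{proposition}\label{p:local}
After a permutation of the $a_i$, there are $F$, $\delta$, standard integers $m,N$, a tuple $\xi\in F^m$ with $h(\xi_i)\ll H$, and internal sets $J\subseteq S$, $U\subseteq X$ with $|J|\gg s$, $\log|U|\gg s$, such that the following holds in $\K_p$ for all $p\in J$, $x\in U$. We have $\nu_p(\xi_i)\ge1$, $\xi_1\ne0$ and
\[
v(x)=\xi_1\Psi_{x,p}(\xi),\qquad \Psi_{x,p}\in\F:=\{\Psi\in1+\m\Z[[T]]:\ |\Psi_{\mathbf a}|\le N^{|\mathbf a|}\}.
\]
Each coefficient of $\Psi_{x,p}$ is an internal function of $(x,p)$.
\end{proposition}

Fix $p\in J$. Let $\mathfrak P\subset\O$ be the prime ideal of the series vanishing at $\xi$ in $\K_p$, and let $d=\dim\O/\mathfrak P$. The ring $\O$ is Noetherian with completion $\Q[[T]]$, so $\C[[T]]$ is flat over it. Hence the ring $\C\{T\}$ of convergent series is flat over $\O$ as well. By the going--down theorem, all minimal primes of $\mathfrak P\C\{T\}$ contract to $\mathfrak P$. Choosing one of dimension $d$, we get an irreducible $d$--dimensional complex analytic germ $\mathcal Y$ at the origin such that
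\begin{equation}\label{f:germ}
f(\xi)=0\ \Longleftrightarrow\ f|_{\mathcal Y}=0\qquad(f\in\O).
\end{equation}
Here $d\ge1$ because $\xi_1\ne0$. Let $\zeta$ be a tuple of $d$ of the variables $T_i$ which are local coordinates at a generic point of $\mathcal Y$.

Given $\kappa$, call a pair $(\Psi,\Psi')\in\F^2$ {\it far} if $\nu_p(\Psi(\xi)-\Psi'(\xi))\le\kappa$. This depends on finitely many coefficients only. Given also integers $K$ and $t$, consider pairs of series
\[
w=(w_1,w_2)=\prod_{l=1}^t\Big(\frac{1-T_1\Psi_l}{1-T_1\Psi_l'},\ \frac{\Psi_l}{\Psi_l'}\Big),\qquad\Psi_l,\Psi_l'\in\F.
\]
We call $w$ {\it active} if all pairs $(\Psi_l,\Psi_l')$ are congruent modulo $\m^K$ to one far pair $(\Psi,\Psi')$. We call it {\it passive} if $\Psi_l\equiv\Psi_l'\pmod{\m^K}$ for every $l$. Write $w^{\mathbf b}=w_1^{b_1}w_2^{b_2}$, and let $\mathcal B$ be the set of integer points of $(0,R]\times(R,2R]$.

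\begin{lemma}\label{l:frame}
Let $K$ be sufficiently large in terms of $p$ and $\kappa$, and let $t\ge K^2$, $1\le R\le t$ be integers. Then the series
\begin{equation}\label{f:frame}
T_1(\Phi-\Phi')\sum_{\mathbf b\in\mathcal B}w^{K\mathbf b}P_{\mathbf b}(\zeta)+\Theta
\end{equation}
does not vanish at $\xi$, provided that

$(i)$ $w$ is active and $(\Phi,\Phi')$ is far;

$(ii)$ the $P_{\mathbf b}$ are integer polynomials, not all zero, of degree less than $t$ in each variable and with coefficients bounded by $2^t$;

$(iii)$ $\Theta$ is a sum of at most $e^{3t}$ terms $\tilde w^{K\mathbf b}\zeta^{\mathbf a}T_1(\Xi-\Xi')$, where $\mathbf b\in\mathcal B$, $\mathbf a\in[0,t)^d$, $\Xi,\Xi'\in\F$, and in each term either $\tilde w$ is passive, or $\tilde w=w$ and $\Xi\equiv\Xi'\pmod{\m^{t^3}}$.
\end{lemma}
\begin{proof}
Fix a polydisc $\mathbb D$ such that $|T_i|\le1/4$ and $|\Psi-1|\le1/2$ on $2\mathbb D$ for all $\Psi\in\F$. By the Schwarz lemma, elements of $\F$ congruent modulo $\m^n$ differ by at most $2^{-n}$ on $\mathbb D$. Choose a representative of $\mathcal Y$ in $\mathbb D$ with connected regular part. By \eqref{f:germ} it is enough to find a regular point at which \eqref{f:frame} is non--zero.

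The set of far pairs is compact for coefficientwise convergence. So we may assume that $(\Psi,\Psi')$ and $(\Phi,\Phi')$ lie in small neighbourhoods of two fixed far pairs. For the fixed pairs put
\[
f=\log\frac{\Psi}{\Psi'},\qquad g=\log\frac{1-T_1\Psi}{1-T_1\Psi'}.
\]
Then $g$ equals $T_1f$ times a unit. Take a holomorphic curve in $\mathcal Y$ through the origin such that, away from the origin, $\mathcal Y$ is regular along the curve, $\zeta$ are local coordinates, and $T_1f\cdot(\Phi-\Phi')\ne0$. Along this curve $g$ vanishes to a higher order than $f$. Therefore, between consecutive arcs on which $\operatorname{Re}g=0$, the limiting argument of $f$ changes by an angle strictly between $0$ and $\pi$. It follows that the curve contains a point $z_0\neq0$ with
\[
\operatorname{Re}g(z_0)=0,\qquad dg(z_0)\ne0,\qquad\operatorname{Re}f(z_0)>0 .
\]
Write $w=(e^{t\tilde g},e^{t\tilde f})$. If our neighbourhoods are small and $K$ is large, then $\tilde g,\tilde f$ are as close to $g,f$ on $\mathbb D$ as we wish. In particular, $|w_2|\ge e^{ct}$ and $|T_1(\Phi-\Phi')|\ge c$ in a fixed neighbourhood of $z_0$.

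Let $b_2$ be the largest second index of a non--zero $P_{\mathbf b}$, and put
$P(\theta,\zeta)=\sum_{b_1}\theta^{b_1}P_{b_1,b_2}(\zeta)$.
This polynomial has integer coefficients. Applying Cauchy's estimate to a coefficient of top degree in $\zeta$, we find $|\theta|=1$ and a point $z_1$, in a prescribed small neighbourhood of $z_0$, with $|P(\theta,z_1)|\ge C^{-t}$.

Consider the complex line through $z_1$, in the coordinates $\zeta$, in a fixed direction on which $dg(z_0)\ne0$. On a small disc of this line $\tilde g$ is a coordinate, and its range contains a fixed segment of the imaginary axis. For large $K$ this segment contains $dt$ points with spacing $2\pi/Kt$ at which $w_1^K=\theta$. The restriction of $P(\theta,\cdot)$ to the line has degree less than $dt$. The Lagrange basis polynomials for our points are bounded at $z_1$ by
\[
\max_j\frac{(CKt)^{dt-1}}{j!\,(dt-1-j)!}\le(C'K)^{dt}.
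\]
So at one of these points the terms of \eqref{f:frame} with second index $b_2$ have a sum of modulus at least $(CK)^{-dt}|w_2|^{Kb_2}$.

At the same point the terms with smaller second index contribute at most $C^t|w_2|^{K(b_2-1)}$, and
\[
|\Theta|\le C^t\exp(CKRt2^{-K})+C^t\exp(CKRt)2^{-t^3}.
\]
Since $|w_2|\ge e^{ct}$ and $b_2>R$, both contributions are negligible for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
{\it Uniform constants.} There are countably many possibilities for $d$, $\zeta$ and the integer constant in Lemma \ref{l:div}$(c)$ applied to $\mathfrak P\Q[[T]]$. One of them occurs on a set of primes of positive outer measure. Replace $J$ by an internal subset of positive measure of the measurable hull of this set. By \eqref{f:Liou} there is $\kappa$ such that any distinct $x,x'\in U$ satisfy $\nu_p(v(x)-v(x'))\le\kappa$ for all but $|J|/100$ primes.

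Call a prime {\it good} if it has the chosen data and the conclusion of Lemma \ref{l:frame} holds for it with a given $K>\kappa+1$. Outer measure is continuous from below. Hence for some standard $K$ we can shrink $J$, keeping at least half of it, to an internal subset of the hull of the good primes. Then
\begin{equation}\label{f:good}
\text{an internal property of all good primes holds at almost all }p\in J .
\end{equation}
All these data are now fixed. Let $L$ be a large standard integer. The constants below do not depend on $L$.

\smallskip
{\it Two shatterings.} Use $\Psi_{x,p}$ modulo $\m^n$ as the symbol of $x$ at $p$. Declare two truncated series far if their difference has $\nu_p\le\kappa$ at $\xi$ in $F$; this is an internal condition. The alphabet has size $\exp(O(n^{m+1}))$. We apply Lemma \ref{l:sh} repeatedly until three quarters of $J$ are covered by disjoint shattered sets. We do this once with $n=K$ and once with $n=2^{9L^2}$.

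Some set of the first family has at least half of its elements covered by the second family. Subsets of shattered sets are shattered. So after subdividing we obtain a set
\[
I=I_1\sqcup\dots\sqcup I_M,\qquad|I|\gg s,\qquad|I_j|\le4^{-L^2}s,\qquad\log M\ll L^2,
\]
such that $I$ is shattered modulo $\m^K$ and every block $I_j$ is shattered modulo $\m^{2^{9L^2}}$. Let $x(\omega)$, $\omega\in\{0,1\}^I$, realize the patterns on $I$. Let $U_j\subseteq U$ consist of $2^{|I_j|}$ solutions realizing the finer patterns on $I_j$.

\smallskip
{\it Multipliers of small height.} For a pair $x=(u,v)$ of non--zero rationals put
\[
\mathbf y(x)=\Delta^{-1}(\ord_qu\cdot\log q,\ \ord_qv\cdot\log q)_{q\in S}.
\]
Each of the $2s$ coordinates varies by $O(1)$ on $X$. Let $\omega$ be uniform, let $\omega^j$ be $\omega$ with the bits in $I_j$ reversed, and set
\[
\mathbf d_j=\mathbb E\big[\mathbf y(x(\omega)/x(\omega^j))\ \big|\ \omega|_{I_j}\big].
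\]
The conditional expectations of a centred function with respect to disjoint blocks are orthogonal. Hence $\mathbb E\sum_j\|\mathbf d_j\|_2^2\ll s$. Fix a pattern $\omega^*$ for which $\sum_j\|\mathbf d_j\|_2^2\ll s$.

Let $\sigma_j(R)$ be the sum of the moduli of those coordinates of $\mathbf d_j$ which exceed $1/R$ in modulus. Then $\sum_i2^{-i}\sum_j\sigma_j(2^i)\ll s$. Since $\sum_{L\le i\le L^2}1/i\ge\log L$, there is $R=2^i$ with $L\le i\le L^2$ and
\[
\sum_j\sigma_j(R)\ll\frac{sR}{i\log L}.
\]
Put $\beta=R^{-2}i\log L$ and $t=R^3$. Select blocks in increasing order of $\sigma_j(R)/|I_j|$ until their total size lies between $\beta s$ and $2\beta s$. From now on $j$ runs over the selected blocks only. Thus $\sum_j\sigma_j(R)\ll s/R$.

Let $\gamma_j$ be the product of $t$ independent copies of $x(\omega)/x(\omega^j)$, conditioned on $\omega=\omega^*$ on $I_j$. By Hoeffding's inequality, for each coordinate $l$,
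\[
\mathbb E\max_j|\mathbf y_l(\gamma_j)-t\mathbf d_{j,l}|\ll\sqrt{t\log2M}\le t/R .
\]
So we can fix the pairs $\gamma_j$ of $S$--units in such a way that
\begin{equation}\label{f:height}
\sum_l\max_j|\mathbf y_l(\gamma_j)|\ll st/R .
\end{equation}
By construction, at a prime $p\in I_j$ the pair $\gamma_j$ is the value of an active pair of series. All other $\gamma_{j'}$ are values of passive pairs.

\smallskip
{\it The double count.} Let $\mathcal W\subset F$ be the set of all numbers
\[
W=\sum_j\ \sum_{\mathbf b\in\mathcal B}\ \sum_{0\le e<t}\ \sum_{\mathbf a\in[0,t)^d}\gamma_j^{K\mathbf b}\,2^e\,\zeta(\xi)^{\mathbf a}\,v(x_{j,\mathbf b,e,\mathbf a}),\qquad x_{j,\mathbf b,e,\mathbf a}\in U_j .
\]
Choosing these solutions is the same as choosing $R^2t^{d+1}$ bits at each prime of the selected blocks.

Suppose that two choices differ at a good prime $p\in I_j$. Then $W-W'$ is the value in $\K_p$ of a series \eqref{f:frame}. Indeed, $(\Phi,\Phi')$ is the far pair at $p$ from the shattering of $I_j$. The coefficients of the $P_{\mathbf b}$ are differences of numbers written in binary with the given bits, so they are not all zero. The series $\Theta$ collects the other blocks and the errors modulo $\m^{2^{9L^2}}\subseteq\m^{t^3}$. Lemma \ref{l:frame} gives $W\ne W'$. By \eqref{f:good}, $W$ determines the bits at all but $o(s)$ of our primes, and so
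\begin{equation}\label{f:lower}
\log|\mathcal W|\gg\beta sR^2t^{d+1}=s\,t^{d+1}\,i\log L .
\end{equation}

On the other hand, by Lemma \ref{l:box}$(i)$ all the numbers $v(x)$, $x\in X$, have a common denominator $e^{O(H)}$. By \eqref{f:height}, all $\gamma_j^{K\mathbf b}$ have a common denominator $e^{O(tH)}$ and size $e^{O(tH)}$. Hence $h(W-W')\ll tH$ for $W,W'\in\mathcal W$. By \eqref{f:Liou} there is an integer $n\asymp t$ such that $W$ is determined by its classes modulo $\{\nu_p\ge n-1\}$ at any half of the primes $p\in J$.

At each $p\in J$ the number $W$ is the value of an integer series. This series is bounded by $e^{O(t)}$ on $R^{-1}\mathbb D$, since $\log\Psi$ and $\log(1-T_1\Psi)$ are $O(1/R)$ there. So its coefficients of degree less than $n$ are at most $\exp(O(ti))$. By Lemma \ref{l:div}$(c)$ and \eqref{f:good}, at almost all $p\in J$ the set $\mathcal W$ meets at most $\exp(O(t^{d+1}i))$ classes. Therefore
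\[
\log|\mathcal W|\ll s\,t^{d+1}\,i .
\]
For large $L$ this contradicts \eqref{f:lower}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:sp} and \ref{c:div}]
For $z\ne0$ the equations $a\pm a'=z$ have the form \eqref{f:unit}. So does the equation $a+z=\lambda(a'+z)$ for $\lambda\ne0,1$. If $|S|\le C\log|A|$, then each of them has $O_{C,\eps}(|A|^\eps)$ solutions in $A$. The remaining quadruples contribute $O(|A|^2)$ to the energies. The Cauchy--Schwarz inequality now gives the bounds for the sumset, the difference set and the product set. For divisors, note that $n$ has at most $\log_2\tau(n)$ distinct prime factors.
\end{proof}

\section{On local expansions of the solutions}\label{sec:local}

In this section we prove Proposition \ref{p:local}. We begin with a probability measure on multiplicative relations. Fix a large standard integer $k$. Let $\varphi\ge0$ be a function on $X$ which maximizes $\|\widehat\varphi\|_{2k}$ subject to $\|\varphi\|_{8/7}=1$. Here the Fourier transform is taken on the group generated by $X$. Let $\P$ be the probability measure on the tuples with $x_1\cdots x_k=x_{k+1}\cdots x_{2k}$ which is proportional to $\prod\varphi(x_i)$. We call $x=x_1$ and $x'=x_{k+1}$ the {\it ends} of a tuple, and the other entries its {\it letters}. Thus $x/x'$ is a product of $k-1$ letters divided by $k-1$ letters.

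By the Lagrange condition, every marginal of $\P$ is $\mu=\varphi^{8/7}$. We discard the points where $\mu=0$. Lemma \ref{l:box}$(ii)$ gives $\|\widehat\varphi\|_{2k}\ge|X|^{1/8}(Ck)^{-s/k}\ge e^{\eps s/20}$ for large $k$. H\"older's inequality and maximality now imply
\begin{equation}\label{f:hyper}
\mu(x)\le\frac{\varphi(x)}{\|\widehat\varphi\|_{2k}}\le e^{-\eps s/20},\qquad\P(x_i\in V_i\text{ for all }i)\le\prod_i\mu(V_i)^{7/8}.
\end{equation}
Applying H\"older's inequality to $\int|\widehat{\varphi1_V}||\widehat{\varphi1_{V'}}||\widehat\varphi|^{2k-2}$, we also get
\begin{equation}\label{f:pattern}
\P(\text{both ends lie in }V,\text{ all letters lie in }V')\ge\P(x\in V,\ x'\in V')^{2k-2}.
\end{equation}

Apply Lemma \ref{l:box}$(i)$ to two independent samples from $\mu$. After a permutation of the $a_i$, there is a set $S_0$ of $\gg s$ primes at which $\mathbb E|\ord_p(a_2/a_2')|\log p\gg\Delta$. The range of $\ord_p(a_2)\log p$ has length $O(\Delta)$. So there are $\delta>0$, independent of $k$, and integers $0\le e_p<e_p'$ with $(e_p'-e_p)\log p\ge\delta\Delta$ such that both sets
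\[
A_p=\{x:\ord_pa_2\ge e_p'\},\qquad B_p=\{x:\ord_pa_2\le e_p\}
\]
have measure at least $2\delta$. We take $k$ so large that $(1-\delta)^{7k/8}\le1/4$. If $\mu(V),\mu(V')\ge\delta$, then by \eqref{f:hyper}, with probability at least $1/2$, the left side of a relation meets $V$ and its right side meets $V'$. By symmetry,
\begin{equation}\label{f:edge}
\P(x\in V,\ x'\in V')\ge1/(2k^2).
\end{equation}

Put $\varpi=\prod_{p\in S_0}p^{(e_p+e_p')/2}$ and $F=\Q(\varpi)$. Markov's inequality gives $h(\varpi)\ll H$. For $p\in S_0$ we have
\begin{equation}\label{f:small}
\nu_p(\varpi)\ge1,\qquad\nu_p(v/\varpi)\ge1\ \text{ on }A_p,\qquad\nu_p(\varpi u/v)\ge1\ \text{ on }B_p .
\end{equation}

Until the last proof of this section, $p\in S_0$ is fixed and constants may depend on it. Divide $B_p$ into {\it classes} by the relation $\nu_p((u/u'-1)/\varpi)\ge1$. Call a tuple a {\it move} in either of two cases:
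\begin{itemize}
\item its ends lie in $B_p$ and its letters lie in $A_p$;
\item its ends lie in $A_p$ and its letters lie in a single class of $B_p$.
\end{itemize}
By \eqref{f:small}, in the first case the ends lie in the same class. In the second case they satisfy $\nu_p(v/v'-1)\ge1$. The {\it degree} of $x$ in a family of moves is the conditional probability of this family given $x_1=x$. For a function $\phi$ put $\nabla\phi=\phi(x)-\phi(x')$.

\begin{lemma}\label{l:exp}
There is an internal set $Z=E_1\sqcup\dots\sqcup E_n$, with $n$ standard, such that the following holds. The sets $E_i$ have positive measure, each lies in $A_p$ or in $B_p$, and $E_1\subseteq A_p$. Almost every move inside $Z$ has both ends in one $E_i$. Further, every set $D$ of sufficiently small measure lies in a set $\overline D$, increasing with $D$, such that $\mu(\overline D)\le2\mu(D)$ and
\begin{equation}\label{f:Poin}
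\sum_i\inf_{\phi_i}\int_{E_i\setminus\overline D}\|\phi-\phi_i\|^2\,d\mu\ll\int_{\text{\rm moves inside }Z\setminus\overline D}\|\nabla\phi\|^2\,d\P
\end{equation}
for all measurable $\phi$ with values in a Euclidean space. The infimum is over constants, and the implied constant depends on neither $D$ nor the dimension.
\end{lemma}
\begin{proof}
Let $A\subseteq A_p$ be internal with $\mu(A)\ge\delta$. Let $B$ be the largest subset of $B_p$ in which all points have degree at least $c_1$ in the moves with ends in $B$ and letters in $A$. Deleting points one at a time, we see that the moves with both ends in $B_p\setminus B$ and letters in $A$ have measure at most $2c_1$. For small $c_1$, estimates \eqref{f:pattern} and \eqref{f:edge} give $\mu(B_p\setminus B)<\delta$, so $\mu(B)\ge\delta$.

If $V$ is the intersection of $B$ with a class, then $c_1\mu(V)\le\mu(V)^{7/4}$ by \eqref{f:hyper}. Hence $B$ meets at most $c_1^{-4/3}$ classes. We can therefore repeat the argument, applying \eqref{f:pattern} to the most popular class. It shows that for small $c_2$ the largest set $A'\subseteq A_p$ with all degrees at least $c_2$, for letters in $B$, has $\mu(A')\ge\delta$. The map $A\mapsto A'$ is monotone. Iterating it from $A_p$, we reach a fixed point. Then all points of $Z=A\cup B$ have degree at least $c_0=\min\{c_1,c_2\}$ in the moves inside $Z$.

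Call a measurable set {\it invariant} if almost no move inside $Z$ has exactly one end in it. By \eqref{f:hyper}, invariant subsets of $Z$ of positive measure have measure at least $c_0^{4/3}$. So $Z$ splits into finitely many minimal invariant sets $E_i$, which we may take to be internal.

Given $D$, put $V_0=\emptyset$. Let $V_{j+1}$ consist of the points which lose degree more than $c_0/2$ when all moves meeting $D\cup V_j$ are deleted. By \eqref{f:hyper},
\[
c_0\mu(V_{j+1})/2\le2k\,\mu(V_{j+1})^{7/8}\mu(D\cup V_j)^{7/8},
\]
where only the entries other than the first are taken into account in the deletion. Thus $\mu(V_{j+1})\ll\mu(D\cup V_j)^7$, and by induction $\mu(V_j)\le\mu(D)$. Put $\overline D=D\cup\bigcup_jV_j$. All degrees inside $Z\setminus\overline D$ are at least $c_0/2$.

Now let $V\subseteq E_i\setminus\overline D$ with $\mu(V)\le\mu(E_i)/2$. If $\mu(V)$ is below a small constant, then the remaining moves from $V$ to its complement have measure at least $c_0\mu(V)/2-\mu(V)^{7/4}\gg\mu(V)$. For larger $V$, the moves inside $Z$ leaving $V$ have measure $\gg1$, since otherwise saturation would produce a proper invariant subset of $E_i$. At most $4k\mu(D)$ of this measure is lost by removing $\overline D$. Cheeger's inequality now gives \eqref{f:Poin}.
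\end{proof}

From now on we consider only moves inside $Z$, and equalities hold almost everywhere. A function on moves is a {\it gradient} if it equals $\nabla\phi$ for a measurable $\phi$. The next lemma is in the spirit of the work of Moore and Schmidt \cite{MS} on coboundaries.

\begin{lemma}\label{l:coc}
$(a)$ Let $\phi$ be a measurable map from $Z$ to a countable abelian group or to $\R$, or an internal map to a hyperfinite abelian group. If $\nabla\phi$ lies in a countable subgroup, then on each $E_i$ the map $\phi$ lies in one coset of this subgroup.

$(b)$ For every measurable function $\psi$ on moves with values in a finitely generated abelian group $G$, there is a least subgroup modulo which $\psi$ is a gradient.
\end{lemma}
\begin{proof}
Fix a small $\eta>0$ and a finite set containing $\nabla\phi$ outside a set of moves of measure $\eta$. A proportion $\gg1$ of the characters $\chi$ satisfy $|\chi-1|\le\eta$ on this finite set, and the bound depends only on $\eta$ and its size. For $\R$ we mean the mean value over all real frequencies. By \eqref{f:Poin}, the average of $\chi(\phi)$ over $E_i$ has modulus at least $1/2$ for each such $\chi$. By Parseval's identity, or Wiener's lemma for $\R$, the map $\phi$ has an atom of mass $\gg1$ on $E_i$. The preimage of the coset of this atom is invariant. This proves $(a)$.

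For $(b)$, enumerate the subgroups $G_j$ modulo which $\psi=\nabla\phi_j$. The gradient of $(\phi_1,\dots,\phi_j)$ is an image of $\psi$. So this map has an atom on $E_i$ whose mass is bounded below independently of $j$. By K\"onig's lemma, all $\phi_j$ are constant on one subset of $E_i$ of positive measure, and we may normalize them to vanish there. The set of $x$ for which $(\phi_j(x))_j$ lies in the image of $G$ is invariant, so it has full measure. Hence $\psi$ is a gradient modulo $\bigcap G_j$.
\end{proof}

An internal partition preserved by the moves has a part of full measure in each $E_i$, since otherwise some union of parts would split $E_i$. So, up to null sets, each $E_i\subseteq B_p$ lies in one class, and $\nu_p(v/v'-1)\ge1$ on each $E_i\subseteq A_p$. Choose $y_i\in E_i$ outside these null sets. For $x\in E_i$ put
\[
\begin{array}{lll}
\tau_i=v(y_i)/\varpi,& f(x)=v(x)/v(y_i)-1&\text{if }E_i\subseteq A_p,\\[2pt]
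\tau_i=\varpi u(y_{i^*})/v(y_{i^*}),& f(x)=(u(x)/u(y_{i^*})-1)/\varpi&\text{if }E_i\subseteq B_p,
\end{array}
\]
where $i^*$ is the least index of a component in the same class as $E_i$. Put also $\tau_0=\varpi$. All these numbers have $\nu_p\ge1$. In the two cases the unit equation gives, respectively,
\[
u(x)=1-\tau_0\tau_i(1+f(x)),\qquad v(x)=v(y_{i^*})(1-\tau_if(x)).
\]
Substitute these formulae for the letters $z_l$ of a move. Use the $u$--coordinate of the relation if the ends lie in $B_p$. Otherwise use the $v$--coordinate; then the factors $v(y_{i^*})$ cancel. We obtain
\begin{equation}\label{f:system}
\nabla f=\Omega\big(\tau;f(x'),f(z_1),\dots,f(z_{2k-2})\big).
\end{equation}
Here $\Omega(T;\cdot)$, with $T=(T_0,\dots,T_n)$, is one of finitely many convergent integer series, and it is determined by the components containing the entries of the move. Each of these series lies in the ideal $(T)$.

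\begin{lemma}\label{l:conv}
There are sets $E_i'\subseteq E_i$ of positive measure such that for all $y_i'\in E_i'$ and $x\in E_1'$ one has
\[
f(x)=\Phi(\tau,f(y_1'),\dots,f(y_n'))\quad\text{in }\K_p
\]
for some $\Phi\in\O$ without constant term.
\end{lemma}
\begin{proof}
We solve \eqref{f:system} first in integer series and then in convergent real series, and we compare the two solutions.

Let $Y=(Y_1,\dots,Y_n)$, $\Lambda=\Z[[T,Y]]$ and $\n_j=(T)\m^{j-1}$. For a series--valued function $g$ on $Z$ put $\partial g=\nabla g-\Omega(T;g(x'),g(z_1),\dots)$. If $\phi$ takes values in an ideal $\fc\subseteq\m$, then
\begin{equation}\label{f:lin}
\partial(g+\phi)\equiv\partial g+\nabla\phi\pmod{\m\fc}.
\end{equation}

{\it Step 1: an integer solution.} We imitate Schlessinger's construction of a hull \cite{Sch}. Start with $\fa_1=(T)$ and with $g_1=Y_i$ on $E_i$. Suppose that $\n_j\subseteq\fa_j$, that $g_j$ is countably valued, and that $\partial g_j\in\fa_j$. The group $\fa_j/\m\fa_j$ is finitely generated. By Lemma \ref{l:coc}$(b)$ there is a least subgroup $\fa_{j+1}$ between $\m\fa_j$ and $\fa_j$ modulo which $\partial g_j$ is the gradient of an $\fa_j$--valued function $\phi$. This subgroup is an ideal. Put $g_{j+1}=g_j-\phi$, so that $\partial g_{j+1}\in\fa_{j+1}$.

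We claim that $\fa_j=\fa_{j+1}+\n_j$. This is clear for $j=1$. For $j>1$, formula \eqref{f:lin} shows that $\partial g_{j-1}$ is a gradient modulo $\fa_{j+1}+\m\fa_{j-1}$. By minimality and induction,
\[
\fa_j=\fa_{j+1}+\m\fa_{j-1}=\fa_{j+1}+\m\fa_j+\n_j=\fa_{j+1}+\n_j .
\]
So $\phi$ may be chosen with values in $\n_j$, and the $g_j$ converge to a function $g$. With $\fa=\bigcap\fa_j$ we have $\fa_j=\fa+\n_j$, $\partial g\in\fa$, and $g\equiv Y_i\pmod{(T)}$ on $E_i$.

Next, there is a tuple $\upsilon$ with $\nu_p(\upsilon_i)\ge1$ such that in $\K_p$
\begin{equation}\label{f:spec}
f=g(\tau,\upsilon),\qquad\fa\text{ vanishes at }(\tau,\upsilon).
\end{equation}
Indeed, suppose that this holds for $g_j$, $\fa_j$ modulo $\{\nu_p\ge j\}$, as it does for $j=1$. Work in the hyperfinite residue ring modulo $\{\nu_p\ge j+1\}$, where countably valued measurable functions agree almost everywhere with internal ones. By \eqref{f:system}, the value of $\partial g_j$ is the gradient of $g_j(\tau,\upsilon)-f$. By Lemma \ref{l:coc}$(a)$, $\partial g_j$ is a gradient modulo the kernel of the evaluation on $\fa_j$. So this kernel contains $\fa_{j+1}$. Hence $f-g_{j+1}(\tau,\upsilon)$ has zero gradient and is constant on each $E_i$. Adding these constants to the $\upsilon_i$ completes the inductive step, and \eqref{f:spec} follows by completeness.

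\smallskip
{\it Step 2: a convergent solution.} Let $\fb=\fa\R[[T,Y]]$, and let $\rho>0$ be small. We shall find coordinates $Y_i'\equiv Y_i\pmod{(T)}$ such that, outside a set of measure $O(\rho^2)$, the series $g(x)$ is congruent modulo $\fb$ to a series $\lambda(x)$ convergent in $(T,Y')$.

On real series in $(T,Y')$ use the Hilbert norm
\[
\|\phi\|^2=\sum_{\mathbf a}|\phi_{\mathbf a}|^2\rho^{2|\mathbf a|}\prod_l(1+a_l)^2 .
\]
It satisfies $\|\phi\psi\|\le C\|\phi\|\|\psi\|$ with $C$ independent of $\rho$. For $\phi\in(T)$, let $\|\phi\|_j$ be the quotient norm modulo $\fb+\n_j$. Thus $\|\phi\|_1=0$. Put $|\phi|_j^2=\|\phi\|_{j+1}^2-\|\phi\|_j^2$. Then $|\phi|_j$ is the norm of the orthogonal projection of $\phi$ onto the image of $\n_j$ in $(T)/(\fb+\n_{j+1})$. Changing the $Y_i'$ by elements of $\n_j$ changes a series from $(T)$ only by an element of $\n_{j+1}$. So it does not affect the norms $\|\cdot\|_l$ with $l\le j+1$.

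Fix a small constant $\rho_0$, within the domain of convergence of all the $\Omega$, and let $\rho$ be much smaller. Start with $Y'=Y$ and $D_1=\emptyset$. At stage $j$ we have a set $Z_j=Z\setminus\overline{D_j}$ such that $\|g-Y_i'\|_j\le\rho_0$ on $Z_j\cap E_i$. Since $\partial g\in\fb$ and $\Omega\in(T)$, on the moves inside $Z_j$ we have
\begin{equation}\label{f:grad}
\|\nabla g\|_{j+1}\ll\rho .
\end{equation}
By \eqref{f:Poin} we can change the $Y_i'$ by elements of $\n_j$ so that
\begin{equation}\label{f:var}
\sum_i\int_{Z_j\cap E_i}|g-Y_i'|_j^2\,d\mu\ll\int_{\text{moves inside }Z_j}|\nabla g|_j^2\,d\P .
\end{equation}
Later changes do not affect this inequality. Obtain $D_{j+1}$ from $D_j$ by adding the points of $Z_j\cap E_i$, for all $i$, at which $\|g-Y_i'\|_{j+1}>\rho_0$.

Sum \eqref{f:var} over the stages performed so far. The sets $Z_j$ decrease, so on each move the terms on the right telescope. By \eqref{f:grad} their total is $O(\rho^2)$. Every point of $D_{j+1}$ contributes at least $\rho_0^2$ on the left. Hence $\mu(D_{j+1})\ll\rho^2$ uniformly in $j$, and the process can be continued indefinitely.

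For $x\in Z^\rho:=\bigcap Z_j$ all the norms $\|g(x)-Y_i'\|_j$ are at most $\rho_0$. The representatives of least norm converge to a representative modulo $\fb$ of norm at most $\rho_0$. Adding $Y_i'$, we get the required $\lambda(x)$, which is measurable in $x$.

\smallskip
{\it Step 3: for arbitrarily small $\rho$, the ideal $\fb$ is generated by series convergent in $(T,Y')$.} Suppose not. By Nakayama's lemma, for every small $\rho$ there is a functional $\pi_\rho$ of norm one on the finite--dimensional space $\fb/\m\fb$ which kills all convergent elements of $\fb$. In particular it kills $\partial\lambda$. By \eqref{f:lin},
\[
\pi_\rho(\partial g)=\nabla\pi_\rho(g-\lambda)\qquad\text{on the moves inside }Z^\rho .
\]
Let $\rho\to0$ along a sequence with $\pi_\rho\to\pi\ne0$. Then $\pi(\partial g)$ is a limit in measure of gradients. Such a limit is itself a gradient. To see this, apply \eqref{f:Poin} with $D=\emptyset$ to $\min\{1,\phi_\pm\}$, where $\phi$ has median zero on every $E_i$. It shows that $\phi$ is small in measure whenever $\nabla\phi$ is. So the potentials converge along a subsequence, after subtracting constants.

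By Lemma \ref{l:coc}$(a)$, the potential of $\pi(\partial g)$ can be taken with values in $\pi(\fa)$. So $\partial g$ is the gradient of an $\fa$--valued function modulo the ideal $\fc=\fa\cap\ker\pi\ne\fa$. By \eqref{f:lin} and the minimality of $\fa_{j+1}$,
\[
\fa\subseteq\fa_{j+1}\subseteq\fc+\m\fa_j=\fc+\n_{j+1}\qquad\text{for all }j .
\]
This contradicts Krull's intersection theorem.

\smallskip
{\it Step 4: comparison.} Fix a small $\rho$ as in Step 3. Let $E_i'$ be the part of $E_i\cap Z^\rho$ on which \eqref{f:spec} holds. For $y_i'\in E_i'$ put $Y_i''=g(y_i')$, so that $\Lambda=\Z[[T,Y'']]$. By the inverse function theorem, a series convergent in $(T,Y')$ is also convergent in the coordinates $(T,\lambda(y_1'),\dots,\lambda(y_n'))$. Replacing each $\lambda(y_i')$ by $Y_i''$ defines an automorphism of $\R[[T,Y]]$ which is the identity modulo $\fb$.

It follows that $\fb$ is generated by series convergent in $(T,Y'')$, and that for $x\in E_1'$ the series $g(x)$ is congruent modulo $\fb$ to such a series. By Lemma \ref{l:div}$(a)$,$(b)$, the normal form $\Phi$ of $g(x)$ modulo $\fa\Q[[T,Y'']]$ is both Eisenstein and convergent. It remains to evaluate it using \eqref{f:spec}.
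\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
In Lemma \ref{l:conv} we have $v(x)=v(y_1)(1+\Phi)$. Put $\xi_1=v(y_1)$. Take for the other $\xi_i$ the arguments of $\Phi$, divided by a standard integer which clears the denominators of $\Phi$. Then $v(x)/\xi_1=\Psi(\xi)$ with $\Psi\in\F$, for a suitable $N$.

The tuple $\xi$ is given by one of countably many standard rational expressions in $\varpi$ and in the coordinates of the solutions $y_i,y_i'$. In particular $h(\xi_i)\ll H$. For a fixed expression and fixed $N$, consider the set of $(p,y,y',x)$ for which $\nu_p(\xi_i)\ge1$ and $v(x)/\xi_1\in\F(\xi)$ in $\K_p$. By compactness of $\F$ this is a countable intersection of internal sets, so it is measurable.

We have shown that the union of these sets has a section of positive measure over each $p\in S_0$. By countable additivity and Fubini's theorem, we can fix $N$ and $\xi$ so that the property holds on an internal set of pairs $(p,x)$ of positive measure. By \eqref{f:Liou} we may also assume that $\xi_1\ne0$ in $\K_p$ for these pairs. Overspill, applied to the truncations of the series, gives an internal choice of the coefficients of $\Psi_{x,p}$.

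Finally, a set of solutions of measure $\gg1$ is paired with at least $cs$ primes each. By \eqref{f:hyper} this set has $\gg e^{\eps s/20}$ elements. Let $J$ be a random subset of $S$ of size $\lfloor\eta s\rfloor$, where $\eta<c/2$. Each of these solutions is paired with all primes of $J$ with probability at least $(c/2)^{\eta s}$. For a small constant $\eta$, some $J$ is therefore paired with a set $U$ of at least $e^{\eps s/40}$ solutions. This proves the proposition, and with it Theorem \ref{t:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABP} R. Agrawal, T. F. Bloom, G. Petridis, {\it More on the sum-product problem for integers with few prime factors}, arXiv:2512.04931.
\bibitem{BS} F. Beukers, H. P. Schlickewei, {\it The equation $x+y=1$ in finitely generated groups}, Acta Arith. 78 (1996), 189--199.
\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut, D. Zhelezov, {\it The sum-product conjecture is false for real numbers}, arXiv:2605.28781.
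\bibitem{BC} J.-B. Bost, F. Charles, {\it Quasi-projective and formal-analytic arithmetic surfaces}, arXiv:2206.14242.
\bibitem{Cut} N. J. Cutland, {\it Nonstandard measure theory and its applications}, Bull. London Math. Soc. 15 (1983), 529--589.
\bibitem{EST} P. Erd\H{o}s, C. L. Stewart, R. Tijdeman, {\it Some diophantine equations with many solutions}, Compositio Math. 66 (1988), 37--56.
\bibitem{ES} P. Erd\H{o}s, E. Szemer\'edi, {\it On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.
\bibitem{Ev84} J.-H. Evertse, {\it On equations in $S$-units and the Thue--Mahler equation}, Invent. Math. 75 (1984), 561--584.
\bibitem{Ev95} J.-H. Evertse, {\it An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995), 215--248.
\bibitem{HRSZ} B. Hanson, M. Rudnev, I. Shkredov, D. Zhelezov, {\it The sum-product problem for integers with few prime factors}, Compositio Math. 161 (2025), 427--446.
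\bibitem{J} Z. Jiang, J. Tidor, Y. Yao, S. Zhang, Y. Zhao, {\it Equiangular lines with a fixed angle}, Ann. of Math. 194 (2021), 729--743.
\bibitem{KS} S. Konyagin, K. Soundararajan, {\it Two $S$-unit equations with many solutions}, J. Number Theory 124 (2007), 193--199.
\bibitem{L} P. Letendre, {\it Relations in the set of divisors of an integer $n$}, arXiv:2404.17424.
\bibitem{MV} S. Mendelson, R. Vershynin, {\it Entropy and the combinatorial dimension}, Invent. Math. 152 (2003), 37--55.
\bibitem{MS} C. C. Moore, K. Schmidt, {\it Coboundaries and homomorphisms for non-singular actions and a problem of H. Helson}, Proc. London Math. Soc. 40 (1980), 443--475.
\bibitem{Sch} M. Schlessinger, {\it Functors of Artin rings}, Trans. Amer. Math. Soc. 130 (1968), 208--222.
\bibitem{Sh} I. D. Shkredov, {\it On some applications of GCD sums to Arithmetic Combinatorics}, arXiv preprint, 2020.
\bibitem{ZZW} K. Zhang, Y. Zeng, Y. Wang, {\it Near-quadratic sum-product estimates in fixed number fields}, arXiv:2610.36930.
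\end{thebibliography}
\end{document}
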